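\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\frakc}{\mathfrak{c}}
\newcommand{\frakl}{\mathfrak{l}}
\newcommand{\fraks}{\mathfrak{s}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\mult}{\mathbf{m}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
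\renewcommand\Im{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Branching laws for Levi subgroups of general linear groups]{Branching laws for unitary representations of $\GL(N,\RR)$ and $\GL(N,\CC)$ restricted to Levi subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We decompose the restriction of every irreducible unitary representation of $\GL(N,\RR)$ or $\GL(N,\CC)$ to every Levi subgroup into a direct integral of irreducible representations, and we determine the measure class and all multiplicities. The multiplicity is constant on the spectrum. It equals one if an associated double flag variety is spherical, and it is infinite otherwise. The branching laws of Ditlevsen and Frahm for Stein's complementary series and Speh representations are special cases.\\
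The proof combines a truncation theorem for the restriction to a maximal parabolic subgroup with a study of the radial parts of the differential operators that realize Speh representations inside degenerate series.
\end{abstract}

\maketitle

\section*{Introduction}

By Vogan's classification \cite{Vog86}, the irreducible unitary representations of a real or complex general linear group are induced from characters, Speh representations and the complementary series attached to them. Ditlevsen and Frahm \cite[Theorem A]{DF25} decomposed the restriction to $\GL(2n-1,\RR)$ of four families of such representations of $\GL(2n,\RR)$, among them Stein's complementary series and Speh representations. Since the center acts by scalars, their theorem is a branching law for the Levi subgroup $\GL(2n-1,\RR)\times\GL(1,\RR)$.

This paper solves the branching problem for \emph{all} irreducible unitary representations and \emph{all} Levi subgroups, over $\RR$ and over $\CC$. For a Levi subgroup $\GL(N-1)\times\GL(1)$ the answer follows from the theory of adduced representations. That theory also gives the spectrum of each single factor of a general Levi subgroup. It does not say which representations of the different factors occur together, or how often, and these are the questions answered here. Two phenomena appear that are absent from \cite{DF25}: infinite multiplicities, and gaps in the spectrum governed by triangle inequalities.

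\subsection*{Branching laws for Levi subgroups}

Let $F=\RR$ or $\CC$, put $G_n=\GL(n,F)$, and write $\times$ for normalized parabolic induction. An irreducible unitary representation $\pi$ of $G=G_N$ is a product of \emph{blocks}
\[
u(\delta,k)\qquad\text{and}\qquad u(\delta,k;s)=|\det|^{s}u(\delta,k)\times|\det|^{-s}u(\delta,k)\qquad(k\geq1,\ 0<s<\tfrac12).
\]
Here either $\delta$ is a unitary character of $G_1$ and $u(\delta,k)=\delta\circ\det$ on $G_k$, or $F=\RR$, $\delta$ is a discrete series of $G_2$ and $u(\delta,k)$ is a Speh representation of $G_{2k}$ (see Section~\ref{sec:dual}). A block is thus a representation of $G_{ek}$ with $e\in\{1,2,4\}$, and we let it contribute $e$ parts equal to $k$ to a partition
\[
\bk=(k_1\geq\dots\geq k_d)
\]
of $N$. We call $\bk$ the \emph{type} and $d$ the \emph{depth} of $\pi$. The representations of depth one are the characters. Let $A^j\pi$ be obtained from $\pi$ by deleting the blocks with $k\leq j$ and replacing $k$ by $k-j$ in the others. Denote central characters by $\omega_\pi$ and put $\eta_\pi=\omega_\pi/\omega_{A\pi}$, where $A=A^1$.

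Let $L=G_{n_1}\times\dots\times G_{n_r}$ be the Levi subgroup attached to a partition $\bn=(n_1\geq\dots\geq n_r)$ of $N$, and assume $d,r\geq2$. Put
\[
\alpha_i=A^{N-n_i}\pi,\qquad m_i=n_i-\sum_{l=1}^d\max(k_l+n_i-N,0),\qquad\omega=\frac{\omega_\pi}{\omega_{\alpha_1}\cdots\omega_{\alpha_r}}.
\]
Then $m_i\geq1$ and $\alpha_i$ is a representation of $G_{n_i-m_i}$. Let $\calT(M)$ be the tempered dual of $M=G_{m_1}\times\dots\times G_{m_r}$, and let $\calT_\omega(M)$ consist of those $\tau=(\tau_1,\dots,\tau_r)$ with $\omega_{\tau_1}\cdots\omega_{\tau_r}=\omega$. Both sets carry a Plancherel measure $d\tau$.

The \emph{weight} of a discrete series of $\GL(2,\RR)$ is its smallest positive $\SO(2)$-weight, an integer $\geq2$. A triple of representations is \emph{balanced} if all three are discrete series of $\GL(2,\RR)$ and each weight is smaller than the sum of the other two. We define $\Omega\subseteq\calT_\omega(M)$ as follows:
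\begin{enumerate}
\item[(a)] If $\pi=(\chi\circ\det)\times D$ with $D$ a discrete series of $\GL(2,\RR)$, $r=2$ and $n_2\geq2$, then $M=G_2\times G_2$ and $\Omega=\{\tau:(D,\tau_1,\tau_2)\text{ is balanced}\}$.
\item[(b)] If $d=3$, $k_3\geq2$ and $\bn=(N-2,2)$, then $M=G_4\times G_2$ and $\Omega=\{(\sigma\times\sigma',\tau_2):(\sigma,\sigma',\tau_2)\text{ is balanced}\}$.
\item[(c)] If $r=3$, $n_3\geq2$ and $\bk=(N-2,2)$, then $M=G_2\times G_2\times G_2$ and $\Omega=\{\tau:(\tau_1,\tau_2,\tau_3)\text{ is balanced}\}$.
\end{enumerate}
In all other cases $\Omega=\emptyset$. In particular, $\Omega$ is always empty for $F=\CC$.

\begin{thmalph}[see Section~\ref{sec:branching}]\label{thm:A}
Let $\pi$ be an irreducible unitary representation of $G_N$ of depth $d\geq2$, and let $L$ be a Levi subgroup with $r\geq2$ factors.
\begin{enumerate}
\item If $d=r=2$, then $m_1=m_2=m:=\min(k_2,n_2)$ and
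\[
\pi|_L\simeq\int^\oplus_{\calT(G_m)}(\alpha_1\times\tau)\boxtimes(\alpha_2\times\eta_\pi\tau^\vee)\,d\tau.
\]
\item In all other cases
\[
\pi|_L\simeq\mult\cdot\int^\oplus_{\calT_\omega(M)\setminus\Omega}(\alpha_1\times\tau_1)\boxtimes\dots\boxtimes(\alpha_r\times\tau_r)\,d\tau.
\]
The multiplicity is $\mult=1$ in the following four cases, and $\mult=\infty$ otherwise:
\begin{itemize}
\item $r=2$ and $n_2=1$;
\item $d=2$ and $k_2=1$;
\item $r=2$ and $d=3$, with $n_2=2$ or $k_3=1$;
\item $d=2$ and $r=3$, with $k_2=2$ or $n_3=1$.
\end{itemize}
\end{enumerate}
In both formulas the integrands are irreducible and pairwise inequivalent.
\end{thmalph}

The infinite-dimensional representations treated in \cite{DF25} have depth two, so their branching laws belong to the case $n_2=1$ of (1); see Remark~\ref{rem:DF}. The list of multiplicity-free cases is symmetric in $\bk$ and $\bn$. By Stembridge's classification \cite{Ste03}, it consists exactly of the pairs for which the product of the complex flag varieties of types $\bk$ and $\bn$ is spherical.

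\subsection*{Truncation and radial parts}

The essential case is $L=G_q\times G_p$ with $p\leq q$. The first step of the proof takes place on the parabolic subgroup $P_{(q,p)}$. Write $\pi=\pi'\times\pi''$, where $\pi'$ is the product of the blocks with $k\geq p$, and let $e$ be the depth of $\pi'$. With $1_p$ the trivial character of $G_p$, the \emph{truncation of $\pi$ at $p$} is
\[
\pi^\flat=\underbrace{1_p\times\dots\times1_p\times(\eta_{\pi'}\circ\det)}_{e\text{ characters of }G_p}\times\pi''.
\]
It is a representation of $G_{N^\flat}$ with $N^\flat=\sum_l\min(k_l,p)$. If $e=0$, then $\pi^\flat=\pi$.

\begin{thmalph}[see Section~\ref{sec:truncation}]\label{thm:B}
For every irreducible unitary representation $\pi$ of $G_N$ and $1\leq p\leq N$,
\[
\pi|_{P_{(N-p,p)}}\simeq A^p\pi\times\big(\pi^\flat|_{P_{(N^\flat-p,p)}}\big),
\]
where the product is defined in \eqref{eq:product}.
\end{thmalph}

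This reduces the problem to the case $k_1\leq p\leq q$, in which $\pi|_L$ turns out to be tempered. The multiplicity-free cases can then be computed by Mackey theory. In the other cases we bound the multiplicity of $\tau$ from below by the rank of an integral of matrix coefficients. The smooth vectors of $\pi\otimes\tau^\vee$ form the image of a differential operator $\calD$ on a product of flag varieties, and the integral is given by the radial part of $\calD$ along the $L$-orbits. We show that the space of generic orbits has positive dimension and that the radial part is non-zero for almost every $\tau$. The rank is then infinite. This argument treats all blocks, including the complementary series, in the same way.

\subsection*{Relation to other work}

The deduction of branching laws for $G_{N-1}$ from adduced representations is explained in \cite{DF25}. It extends to all $\pi$ by \cite{AGS15} and the Whittaker--Plancherel formula, and we claim no novelty for that case. The method of \cite{DF25} also decomposes individual vectors by explicit symmetry breaking operators, whereas Theorem~\ref{thm:A} is a statement about unitary equivalence.

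Venkatesh \cite{Ven05} studied restriction to Levi subgroups from the point of view of weak containment, and the shape $\alpha_i\times\tau_i$ of the constituents is in line with his results. For $\bk=(N-1,1)$ and $r=2$, the branching law is due to Kobayashi--{\O}rsted--Pevzner \cite[Theorem 10.1]{KOP11} over $\RR$ and to M\"ollers--Schwarz \cite{MS13} over $\CC$. Restrictions of complex principal series were considered by Anh \cite{Anh71}. Over $p$-adic fields, Ito \cite{Ito21} constructed symmetry breaking operators from Speh representations to the analogues of the integrands in Theorem~\ref{thm:A}~(1). When all parts of $\bk$ equal $p$, Theorem~\ref{thm:B} is an archimedean relative of the Kirillov--Shalika model of Lapid--Mao \cite{LM20}.

Balanced triples come from the tensor products for $\SL(2,\RR)$ computed by Repka \cite{Rep78}; see also Prasad \cite{Pra90}. Our decay estimate is similar to the temperedness criteria of Benoist--Kobayashi \cite{BK17}. Describing a spectral decomposition by integrals of matrix coefficients is a familiar idea; see for instance \cite[Section 6]{SV17}. The differential operators we use are taken from Sahi--Stein \cite{SS90} and Gourevitch--Sahi--Sayag \cite{GSS15}.

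\subsection*{Notation}

For a sequence $\bb$ of non-negative integers, $P_\bb$ is the group of invertible block upper triangular matrices with block sizes $\bb$. We write $Z_n$ for the center of $G_n$, $Z=Z_N$, and $U_n$ for the upper triangular unipotent group. The absolute value on $F$ is the normalized one. We fix a non-trivial unitary character $\psi$ of $F$ and use the same letter for the character $u\mapsto\psi(\sum u_{i,i+1})$ of $U_n$. For a character $\chi$ of $F^\times$, we write $\chi_n$ for $\chi\circ\det$ on $G_n$ and $\chi\tau$ for $\chi_n\otimes\tau$. The contragredient of $\tau$ is $\tau^\vee$. Unless stated otherwise, representations are unitary on separable Hilbert spaces and $\Ind$ is unitary induction.

\section{Unitary representations and Plancherel formulas}

This section collects the known results on which the paper relies. We also use Mackey's theorems \cite{Mac52,Mac58} freely, together with two standard facts: induction commutes with direct integrals, and measurable fields of representations that are equivalent almost everywhere have equivalent direct integrals.

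\subsection{The unitary dual}\label{sec:dual}

By a discrete series we mean an irreducible unitary representation of $\GL(2,\RR)$ that is square integrable modulo the center. If $\delta$ is a discrete series or a unitary character of $G_1$, then $u(\delta,k)$ is the Langlands quotient of
\[
|\det|^{\frac{k-1}2}\delta\times|\det|^{\frac{k-3}2}\delta\times\dots\times|\det|^{-\frac{k-1}2}\delta.
\]

\begin{theorem}[{see \cite{Vog86,Tad09}}]\label{thm:dual}
Every product of blocks is irreducible and unitarizable, and does not depend on the order of the factors. Every irreducible unitary representation of $G_N$ is such a product, with blocks that are unique up to order.
\end{theorem}

The tempered representations are the products of blocks $u(\delta,1)=\delta$. The last sentence of Theorem~\ref{thm:A} therefore follows from Theorem~\ref{thm:dual}. Note that a block $u(\delta,k)$ contributes $\omega_\delta$ to $\eta_\pi$ and a block $u(\delta,k;s)$ contributes $\omega_\delta^2$, independently of $k$.

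\subsection{Adduced representations}

For representations $\alpha$ of $G_c$ and $\rho$ of $P_{(a,\bb)}$, inflate $\alpha\boxtimes\rho$ to $P_{(c,a,\bb)}$ and put
\begin{equation}\label{eq:product}
\alpha\times\rho=\Ind_{P_{(c,a,\bb)}}^{P_{(c+a,\bb)}}(\alpha\boxtimes\rho).
\end{equation}
For empty $\bb$ this is the usual product. For a unitary character $\eta$ of $F^\times$ let
\[
\kappa_{d,\eta}=\Ind_{Z_dU_d}^{P_{(d-1,1)}}(\eta\otimes\psi).
\]

\begin{theorem}[{see \cite{Sah89,Sah90,SS90,Bar03,GS13,AGS15}}]\label{thm:adduced}
If $\pi$ is an irreducible unitary representation of $G_N$ of depth $d$, then $\pi|_{P_{(N-1,1)}}\simeq A\pi\times\kappa_{d,\eta_\pi}$.
\end{theorem}

The references state this for the mirabolic subgroup, where it says that $A\pi$ is the adduced representation of $\pi$. Our form follows because $P_{(N-1,1)}$ is the direct product of the mirabolic subgroup and $Z$.

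\subsection{Plancherel formulas and tensor products}\label{sec:plancherel}

Let $M$ be a product of general linear groups. Each $\tau\in\calT(M)$ is induced from factors $|\det|^{it_\gamma}\delta_\gamma$, where $t_\gamma\in\RR$ and $\delta_\gamma$ is a character or discrete series of $G_{e_\gamma}$, $e_\gamma\in\{1,2\}$, that is trivial on positive scalars. Thus $\calT(M)$ is a countable union of families parameterized by the $t_\gamma$. In each family that meets $\calT_\omega(M)$, this subset is given by an affine hyperplane $\sum_\gamma e_\gamma t_\gamma=\mathrm{const}$. The class of $d\tau$ is the Lebesgue class on the families, respectively on these hyperplanes. In particular, Fubini's theorem allows us to integrate over the factors of $M$ one at a time.

The Plancherel formula for $G_m$ gives, for any representation $\sigma$ of the diagonal subgroup,
\begin{equation}\label{eq:plancherel}
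\Ind_{\Delta G_m}^{G_m\times G_m}\sigma\simeq\int^\oplus_{\calT(G_m)}\tau\boxtimes(\sigma\otimes\tau^\vee)\,d\tau.
\end{equation}
Every $\tau\in\calT(G_m)$ has a unique Whittaker model. The Whittaker--Plancherel formula (see \cite[Chapter 15]{Wal92} and \cite[Section 2]{BP21}) therefore reads
\begin{equation}\label{eq:whittaker}
\Ind_{U_m}^{G_m}\psi\simeq\int^\oplus_{\calT(G_m)}\tau\,d\tau,\qquad\Ind_{Z_mU_m}^{G_m}(\omega\otimes\psi)\simeq\int^\oplus_{\calT_\omega(G_m)}\tau\,d\tau.
\end{equation}
The second formula follows from the first for almost every $\omega$, and then for every $\omega$ by twisting with $|\det|^{it}$.

\begin{lemma}\label{lem:tensor}
Let $m\geq2$, let $\sigma$ be an irreducible representation of $G_m$ of type $(m-1,1)$, and let $\tau\in\calT(G_m)$. Then $\sigma\otimes\tau\simeq\int^\oplus\tau'\,d\tau'$, where the integral runs over those $\tau'\in\calT_{\omega_\sigma\omega_\tau}(G_m)$ for which $(\sigma,\tau,\tau')$ is not balanced.
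\end{lemma}

\begin{proof}
Suppose that $\sigma$ is induced from a unitary character $\chi$ of $P=P_{(m-1,1)}$. Then Theorem~\ref{thm:adduced} gives
\[
\sigma\otimes\tau\simeq\Ind_P^{G_m}(\chi\otimes\tau|_P)\simeq\Ind_{Z_mU_m}^{G_m}(\omega_\sigma\omega_\tau\otimes\psi),
\]
and we apply \eqref{eq:whittaker}. Otherwise $m=2$ and $\sigma$ is a discrete or complementary series. If $\tau$ is a principal series, the same argument works with $\sigma$ and $\tau$ exchanged.

It remains to treat $F=\RR$ and $\tau$ a discrete series of weight $b$. Let $D_c^\pm$ be the discrete series of $\SL(2,\RR)$ of weight $\pm c$. Repka \cite{Rep78} proved that
\begin{gather*}
D_a^+\otimes D_b^+\simeq\bigoplus_{c\geq a+b}D_c^+,\qquad D_a^-\otimes D_b^+\simeq\calC\oplus\bigoplus_{2\leq c\leq|a-b|}D_c^{\sgn(b-a)},\\
\sigma_0\otimes D_b^+\simeq\calC\oplus\bigoplus_{c\geq2}D_c^+\qquad(\sigma_0\text{ a complementary series}).
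\end{gather*}
Here $c$ has the parity dictated by the central character, and $\calC$ is the multiplicity-free integral of the unitary principal series of that parity. Now $\tau$ is induced from an extension of $D_b^+$ to $\RR_{>0}\times\SL(2,\RR)$, and a discrete series of weight $a$ restricts to $D_a^+\oplus D_a^-$. Inducing the displayed formulas to $G_2$ gives the claim, since a principal series of $\SL(2,\RR)$ induces to the sum of its two extensions with the given central character.
\end{proof}

\section{Restriction to maximal parabolic subgroups}

We prove Theorem~\ref{thm:B} and use it to reduce the branching problem for $r=2$ to a special class of pairs $(\pi,L)$.

\subsection{Two applications of Mackey theory}

\begin{lemma}\label{lem:star}
To representations $\kappa$ of $P_{(f,p)}$ and $\rho$ of $P_{(a,\bb)}$ one can attach a representation $\kappa*\rho$ of $P_{(f+a,p,\bb)}$ with the following property. If $c\geq0$, and $\alpha$, $\beta$ are representations of $G_c$, $G_{c+f+p}$ with $\beta|_{P_{(c+f,p)}}\simeq\alpha\times\kappa$, then
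\[
(\beta\times\rho)|_{P_{(c+f+a,p,\bb)}}\simeq\alpha\times(\kappa*\rho).
\]
\end{lemma}

\begin{proof}
Let $S_f\subseteq P_{(f,a,p,\bb)}$ be the subgroup in which the block in position $(2,3)$ vanishes. It preserves $V=F^f\oplus0\oplus F^p\oplus0$. It acts on $V$ through $P_{(f,p)}$, and on the quotient by $V$ through $P_{(a,\bb)}$. Define
\[
\kappa*\rho=\Ind_{S_f}^{P_{(f+a,p,\bb)}}(\kappa\boxtimes\rho).
\]
The representation $\beta\times\rho$ is realized over the Grassmannian of subspaces of codimension $a$ in $F^{c+f+a+p}$. Those transversal to $F^{c+f+a}$ form an orbit of $P_{(c+f+a,p,\bb)}$ of full measure, with stabilizer $S_{c+f}$. The restriction in question is therefore $(\alpha\times\kappa)*\rho$. By induction in stages, both $(\alpha\times\kappa)*\rho$ and $\alpha\times(\kappa*\rho)$ are induced from $\alpha\boxtimes\kappa\boxtimes\rho$ on the group of block upper triangular matrices with diagonal blocks in $G_c$ and $S_f$.
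\end{proof}

Fix $p\geq1$ and abbreviate $Q_n=P_{(n-p,p)}$. For $g\in Q_n$ let $\bar g\in G_p$ be its lower right block, and let $R_n$ be the kernel of $g\mapsto\bar g$. Assume $n\geq2p$. On the unipotent radical $U\simeq F^{(n-p)\times p}$ of $Q_n$, let $\psi(x)$ denote the value of $\psi$ at the trace of the lowest $p\times p$ block of $x$. This character has an orbit of full measure under the Levi factor $G_{n-p}\times G_p$, and its stabilizer is
\[
\widetilde Q_{n-p}=\{\diag(g,\bar g):g\in Q_{n-p}\}\simeq Q_{n-p}.
\]
For a representation $\rho$ of $Q_{n-p}$ we put $\Phi\rho=\Ind_{\widetilde Q_{n-p}U}^{Q_n}(\rho\otimes\psi)$. Note that
\begin{equation}\label{eq:PhiLevi}
(\Phi\rho)|_{G_{n-p}\times G_p}\simeq\Ind_{\widetilde Q_{n-p}}^{G_{n-p}\times G_p}\rho.
\end{equation}

\begin{lemma}\label{lem:Phi}
Let $n\geq2p$.
\begin{enumerate}
\item For representations $\sigma'$ of $G_p$ and $\sigma$ of $G_{n-p}$ we have $(\sigma'\times\sigma)|_{Q_n}\simeq\Phi(\sigma|_{Q_{n-p}}\otimes\sigma')$, where $\sigma'$ is evaluated at $\bar g$.
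\item For every representation $\alpha$ of $G_c$ we have $\alpha\times\Phi\rho\simeq\Phi(\alpha\times\rho)$.
\item If $\rho|_{R_{n-p}}$ is irreducible, then so is $(\Phi\rho)|_{R_n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complements of $F^{n-p}$ form a $Q_n$-orbit of full measure in the Grassmannian of $p$-planes, with stabilizer $G_{n-p}\times G_p$. Hence $(\sigma'\times\sigma)|_{Q_n}\simeq L^2(U)\otimes(\sigma\boxtimes\sigma')$, and the Fourier transform on $U$ gives (1). In (2), induction in stages shows that both sides are induced from the same representation of the same subgroup. For (3), note that $G_{n-p}$ is already transitive on the orbit of $\psi$, with stabilizer $R_{n-p}$. So $(\Phi\rho)|_{R_n}\simeq\Ind_{R_{n-p}U}^{R_n}(\rho\otimes\psi)$, which is irreducible by Mackey's theorem on semidirect products.
\end{proof}

\subsection{The truncation theorem}\label{sec:truncation}

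\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume $e\geq1$. If the theorem holds for $\pi'$, then Lemma~\ref{lem:star}, applied with $\rho=\pi''$ to both $\beta=\pi'$ and $\beta=(\pi')^\flat$, gives it for $\pi$. So let $\pi=\pi'$, and put $\eta=\eta_\pi$ and $\Pi=A^p\pi\times(\pi^\flat|_{Q_{ep}})$.

We first compare $\pi$ and $\Pi$ on $P'=P_{(N-p,1^p)}$, where $1^p=(1,\dots,1)$. For $0\leq j<p$, the representation $A^j\pi$ has depth $e$ and $\eta_{A^j\pi}=\eta$. Put $\rho_1=\kappa_{e,\eta}$ and $\rho_{j+1}=\kappa_{e,\eta}*\rho_j$. Theorem~\ref{thm:adduced} and Lemma~\ref{lem:star} show inductively that
\[
\pi|_{P_{(N-j,1^j)}}\simeq A^j\pi\times\rho_j\qquad(1\leq j\leq p).
\]
The same applies to $\pi^\flat$ with the same $\rho_j$, so $\pi^\flat|_{P_{(ep-p,1^p)}}\simeq\rho_p$. Hence $\pi|_{P'}\simeq A^p\pi\times\rho_p\simeq\Pi|_{P'}$.

By Lemma~\ref{lem:Phi}~(1) and (2) we have $\Pi\simeq\Phi^{e-1}(A^p\pi\boxtimes\eta_p)$, where $A^p\pi\boxtimes\eta_p$ is inflated to $P_{(N-ep,p)}$. By part (3) of that lemma, $\Pi|_{R_N}$ is irreducible.

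Realize $\pi$ and $\Pi$ on the same space so that they agree on $P'$. The group $R_N$ lies in $P'$ and is normal in $Q_N$. By Schur's lemma, $\pi(g)\Pi(g)^{-1}$ is a scalar for every $g\in Q_N$. These scalars define a character of $Q_N/R_N=G_p$ that is trivial on the Borel subgroup $P'/R_N$. Such a character is trivial.
\end{proof}

\subsection{Reduced pairs}

We call $(\pi,G_q\times G_p)$ a \emph{reduced pair} if $k_1\leq p\leq q$ and every block of $\pi$ with $k=p$ is a character. For a reduced pair, $\alpha_1$ and $\alpha_2$ are representations of the trivial group $G_0$, $M=L$ and $\omega=\omega_\pi$.

\begin{corollary}\label{cor:reduction}
Let $d\geq2$ and $L=G_q\times G_p$ with $p\leq q$. Then $m_2=\min(p,N-k_1)$, and there is a reduced pair $(\pi^*,M)$ with the following properties:
\begin{enumerate}
\item The parts of the type of $\pi^*$ are $\min(k_l,m_2)$, and $\pi$, $\pi^*$ have the same blocks with $k<m_2$. Moreover, $\eta_{\pi^*}=\eta_\pi$ and $\omega_{\pi^*}=\omega$.
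\item $\pi|_L$ is obtained from $\pi^*|_M$ by the induction functor $\tau_1\boxtimes\tau_2\mapsto(\alpha_1\times\tau_1)\boxtimes(\alpha_2\times\tau_2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $q'=N^\flat-p$. The factor $G_q$ is transitive on the Grassmannian over which the product in Theorem~\ref{thm:B} is realized. So $\pi|_L$ is obtained from $\pi^\flat|_{G_{q'}\times G_p}$ by forming the product with $\alpha_1=A^p\pi$ in the first factor.

If no part or at least two parts of $\bk$ are $\geq p$, then $q'\geq p$ and $k_1\leq q$. If exactly one part is $\geq p$, then $q'=N-k_1$. Thus for $k_1\leq q$ we have $q'\geq p$ and can take $\pi^*=\pi^\flat$.

If $k_1>q$, then $\pi=\chi_{k_1}\times\pi''$ and $\pi^\flat=\chi_p\times\pi''$, where $\pi''$ is a representation of $G_{q'}$ and $1\leq q'<p$. Exchange the two factors of $G_{q'}\times G_p$ and let $\pi^*$ be the truncation of $\pi^\flat$ at $q'$. The claim follows from a second application of Theorem~\ref{thm:B}, because $A^{q'}\pi^\flat=\chi_{p-q'}=\chi_{k_1-q}=\alpha_2$.
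\end{proof}

\section{Multiplicity-free restrictions}

We now treat the reduced pairs for which Theorem~\ref{thm:A} asserts multiplicity one. Call a reduced pair $(\pi,G_q\times G_p)$ \emph{spherical} if one of the following holds:
\begin{enumerate}
\item[(S1)] $d=2$;
\item[(S2)] $p=1$;
\item[(S3)] $p\geq2$ and $\bk=(p,p-1,1)$;
\item[(S4)] $p\geq2$ and $\bk=(p,p,1)$;
\item[(S5)] $p=2$ and $\bk=(2,2,2)$.
\end{enumerate}

\begin{proposition}\label{prop:spherical}
Theorem~\ref{thm:A} holds for spherical reduced pairs.
\end{proposition}

\begin{proof}
If $\pi=\chi_p\times\sigma$, then Lemma~\ref{lem:Phi}~(1) and \eqref{eq:PhiLevi} give
\begin{equation}\label{eq:onecharacter}
\pi|_L\simeq\Ind_{\widetilde Q_q}^L(\sigma|_{Q_q}\otimes\chi_p).
\end{equation}

\emph{Case} (S1). Here $k_1=k_2=p=q$, so $\pi$ is a product of two characters. By \eqref{eq:onecharacter}, $\pi|_L$ is induced from the character $\eta_\pi\circ\det$ of $\Delta G_p$. Apply \eqref{eq:plancherel}.

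\emph{Case} (S2). Here $d=N$ and $L=G_{N-1}\times Z$. Theorem~\ref{thm:adduced} gives $\pi|_{G_{N-1}}\simeq\Ind_{U_{N-1}}^{G_{N-1}}\psi$. Apply \eqref{eq:whittaker}.

\emph{Case} (S3). Here $q=p$ and $\pi=\chi_p\times\sigma$ with $\sigma$ of type $(p-1,1)$. By \eqref{eq:onecharacter} and \eqref{eq:plancherel},
\[
\pi|_L\simeq\int^\oplus_{\calT(G_p)}\tau\boxtimes(\chi\sigma\otimes\tau^\vee)\,d\tau.
\]
Apply Lemma~\ref{lem:tensor}. Balanced triples occur only if $\sigma$ is a discrete series, and then they give the set $\Omega$ in (a).

\emph{Case} (S4). Here $q=p+1$ and $\pi=\chi_p\times\sigma$ with $\sigma=\chi_p'\times\chi''_1$. As in the proof of Lemma~\ref{lem:Phi}, $\sigma|_{Q_{p+1}}$ is induced from a character of $G_1\times G_p$. By \eqref{eq:onecharacter}, $\pi|_L$ is induced from a unitary character of the subgroup $Z\times H$ of $L$, where $H=\{(\diag(1,g),g):g\in G_p\}$. By \eqref{eq:plancherel} and case (S2),
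\[
\Ind_H^L1\simeq L^2(G_{p+1})\simeq\int^\oplus_{\calT(G_{p+1})}\tau_1\boxtimes\tau_1^\vee|_{G_p}\,d\tau_1\simeq\int^\oplus_{\calT(L)}\tau\,d\tau.
\]
Decomposing under $Z$, we find $\Ind_{Z\times H}^L(\omega'\boxtimes1)\simeq\int^\oplus_{\calT_{\omega'}(L)}\tau\,d\tau$ for almost every $\omega'$. Every unitary character of $Z\times H$ extends to $L$, so twisting gives the claim for $\pi|_L$.

\emph{Case} (S5). Here $L=G_4\times G_2$. Let $Q=P_{(2,2)}$, let $U$ be its unipotent radical, and embed $G_2$ in $Q$ by $g\mapsto\diag(g,g)$. By \eqref{eq:onecharacter} and Lemma~\ref{lem:Phi}~(1), $\pi|_L$ is a twist by a character of
\[
\calW=\Ind_{\Delta G_2\ltimes U}^{G_4\times G_2}\psi.
\]
We compute the representation of $G_4\times Q$ on $L^2(G_4)$ in two ways. First, it is induced from the trivial character of $\Delta Q$. Induction in stages through $\Delta Q\cdot(U\times U)$ and the Fourier transform on $U$ show that it is induced from the character $\psi^{-1}\boxtimes\psi$ of $\Delta G_2\ltimes(U\times U)$. Conjugation by $\diag(1,1,-1,-1)\in G_4$ replaces $\psi^{-1}$ by $\psi$. So the representation is $\Phi\calW$, with $\Phi$ applied in the second variable.

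Second, every $\tau_1\in\calT(G_4)$ can be written, measurably in $\tau_1$, as $\sigma\times\sigma'$ with $\sigma,\sigma'\in\calT(G_2)$. By \eqref{eq:plancherel} and Lemma~\ref{lem:Phi}~(1), the same representation equals $\int^\oplus\tau_1\boxtimes\Phi(\sigma^\vee\otimes\sigma'^\vee)\,d\tau_1$. The imprimitivity theorem for the normal subgroup $\{1\}\times U$ allows us to cancel $\Phi$, so
\[
\calW\simeq\int^\oplus_{\calT(G_4)}\tau_1\boxtimes(\sigma^\vee\otimes\sigma'^\vee)\,d\tau_1.
\]
Lemma~\ref{lem:tensor} now gives the claim, with $\Omega$ as in (b).
\end{proof}

\section{Infinite multiplicities}

Throughout this section $(\pi,L)$, with $L=G_q\times G_p$, is a reduced pair that is not spherical. In particular, $d\geq3$ and $p\geq2$. Our goal is the following statement.

\begin{theorem}\label{thm:infinite}
For a non-spherical reduced pair, $\pi|_L\simeq\infty\cdot\int^\oplus_{\calT_\omega(L)}\tau\,d\tau$.
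\end{theorem}

Both the analysis and the geometry in the proof are controlled by one elementary lemma, which is proved in Appendix~\ref{app:inequality}.

\begin{lemma}\label{lem:inequality}
Let $\bk$ be any partition of $N=p+q$ with $k_1\leq p\leq q$, and let $d$ be its length. For integers $0\leq i\leq p$, $0\leq j\leq q$ and $0\leq\mu_l\leq k_l$ with $0<i+j=\sum_l\mu_l<N$, put
\[
\Gamma=i(q-j)+j(p-i)-\sum_l\mu_l(k_l-\mu_l).
\]
\begin{enumerate}
\item We have $\Gamma\geq0$, and $\Gamma>0$ if $d\geq3$.
\item If none of \textup{(S1)--(S5)} holds and $(i,j)=(\frac p2,\frac q2)$, then $\Gamma\geq2$.
\item If none of \textup{(S1)--(S5)} holds, then $c:=pq+1-\frac12\sum_lk_l(k_l+1)>0$.
\end{enumerate}
\end{lemma}

\subsection{Integrals of matrix coefficients}

Let $K_L\subseteq K$ be the standard maximal compact subgroups of $L$ and $G$, and let $\Xi_L$, $\Xi_G$ be Harish-Chandra's functions. For $g\in K_L\diag(t_1,\dots,t_N)K_L$ put $a_\nu=\log|t_\nu|$ and $\|g\|=\|a\|=\max_\nu a_\nu-\min_\nu a_\nu$. We write $\pi^\infty$ for the space of smooth vectors.

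\begin{proposition}\label{prop:decay}
There are $\varepsilon>0$ and a continuous seminorm $\mathsf q$ on $\pi^\infty$ such that
\[
|\langle\pi(g)v,v'\rangle|\leq\mathsf q(v)\mathsf q(v')\,\Xi_L(g)e^{-\varepsilon\|g\|}\qquad(g\in L,\ v,v'\in\pi^\infty).
\]
\end{proposition}

\begin{proof}
By Section~\ref{sec:dual}, $\pi$ is a subquotient of a representation induced from a tempered representation twisted by a real exponent $\theta\in\RR^N$. Each part $k_l$ contributes to $\theta$ the entries
\[
s_l+\tfrac{k_l-1}2,\ s_l+\tfrac{k_l-3}2,\ \dots,\ s_l-\tfrac{k_l-1}2.
\]
Here $s_l=0$, except that the parts of the blocks $u(\delta,k;s)$ come in pairs with $s_l=\pm s$. These parts are smaller than $p$, because the pair is reduced.

Smooth matrix coefficients of a tempered representation are bounded by $\Xi$ times continuous seminorms \cite{CHH88,Sun09}. Integrating this bound over $K$, we bound the smooth matrix coefficients of the induced representation by the spherical function with parameter $\theta$, times continuous seminorms. By the Casselman--Wallach theorem \cite[Chapter 11]{Wal92}, the bound passes to the subquotient $\pi^\infty$. The spherical function is at most $e^{h_\theta(a)}\Xi_G(g)$, where $h_\theta(a)=\max_{w\in S_N}\langle w\theta,a\rangle$. Moreover,
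\[
\frac{\Xi_G(g)}{\Xi_L(g)}\leq C(1+\|a\|)^Ce^{-\varrho(a)},\qquad\varrho(a)=\frac12\sum_{\nu\leq q<\nu'}|a_\nu-a_{\nu'}|;
\]
see \cite[Chapter VII, \S8]{Kna86} for these standard estimates.

The functions $h_\theta$, $\varrho$ and $\|\cdot\|$ are invariant under adding multiples of $(1,\dots,1)$, and they are linear on each Weyl chamber of $G$. It therefore suffices to show $h_\theta(a)<\varrho(a)$ for non-constant $a\in\{0,1\}^N$. Suppose that $a$ has $j$ ones among its first $q$ entries and $i$ ones among the others. If all $s_l$ vanish, then $2\varrho(a)-2h_\theta(a)$ is the minimum of $\Gamma$ over all admissible $(\mu_l)$. This is positive by Lemma~\ref{lem:inequality}~(1).

In general, give each pair its own parameter in $[0,\frac12]$. Then $h_\theta(a)$ is a convex function on a cube. At parameter $\frac12$, a pair of parts $k,k$ has the same entries as the parts $k+1,k-1$ at parameter $0$, and $k+1\leq p$. By Lemma~\ref{lem:inequality}~(1) we have $h_\theta(a)\leq\varrho(a)$ at all vertices of the cube, with strict inequality at the origin. A point with all coordinates smaller than $\frac12$ is a convex combination of the vertices in which the origin has positive weight. The claim follows.
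\end{proof}

The function $\Xi_L(g)^2e^{-\varepsilon\|g\|}$ is integrable on $L/Z$. For every $\tau\in\calT_\omega(L)$ we thus obtain a continuous sesquilinear form on $\pi^\infty\otimes\overline{\tau^\infty}$, given by
\[
B_\tau(v\otimes w,v'\otimes w')=\int_{L/Z}\langle\pi(g)v,v'\rangle\overline{\langle\tau(g)w,w'\rangle}\,dg.
\]

\begin{proposition}\label{prop:rank}
We have $\pi|_L\simeq\int^\oplus_{\calT_\omega(L)}\tau\otimes\calM_\tau\,d\tau$ for Hilbert spaces $\calM_\tau$, and $\dim\calM_\tau\geq\rank B_\tau$ for almost every $\tau$.
\end{proposition}

\begin{proof}
Write $L=\RR_{>0}\times L^1$ with $L^1=\{g\in L:|\det g|=1\}$. Since $\pi$ has a central character, we may work on $L^1$, whose intersection with $Z$ is compact. Normalize $d\tau$ to be the Plancherel measure of $L^1$. By Proposition~\ref{prop:decay}, the smooth matrix coefficients of $\pi$ lie in $L^2(L^1)$. Hence $\pi|_{L^1}$ embeds in a multiple of the regular representation, by Godement's theorem \cite[13.8.6]{Dix77}. This gives the first assertion.

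View the component $v_\tau$ of a vector $v$ as a Hilbert--Schmidt operator from $\overline{\calM_\tau}$ to the space $\calH_\tau$ of $\tau$. For $v,v'\in\pi^\infty$ put $\phi(g)=\langle\pi(g)v,v'\rangle$, and let $\widehat\phi(\tau)=\int\phi(g)\tau(g^{-1})\,dg$ be its Fourier transform in the $L^2$-sense. For $f\in C_c(L^1)$,
\[
\int\tr\big(\tau(f)v_\tau v_\tau'^*\big)\,d\tau=\int_{L^1}f(g)\phi(g)\,dg=\int\tr\big(\tau(f)\widehat\phi(\tau)\big)\,d\tau.
\]
Replace $f$ by $f*f'$. The field $\tau(f')(v_\tau v_\tau'^*-\widehat\phi(\tau))$ has integrable trace norm, and the fields $\tau(f)$ are ultraweakly dense among all bounded measurable fields of operators. So the former field vanishes almost everywhere. Letting $f'$ run through an approximate identity, we get $\widehat\phi(\tau)=v_\tau v_\tau'^*$ almost everywhere.

The transform $\widehat\phi(\tau)$ is almost everywhere the limit of the integrals over a suitable exhausting sequence of compact sets. Since $B_\tau$ converges absolutely, for almost every $\tau$ and all smooth $w,w'$ we obtain
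\[
B_\tau(v\otimes w,v'\otimes w')=\langle\widehat\phi(\tau)w',w\rangle=\langle v_\tau'^*w',v_\tau^*w\rangle,
\]
with Haar measures normalized compatibly. Let $v,v'$ run through a countable dense subset of $\pi^\infty$. By continuity, $\rank B_\tau\leq\dim\calM_\tau$ almost everywhere.
\end{proof}

It remains to show that $B_\tau$ has infinite rank for almost every $\tau$.

\subsection{Differential operators between degenerate series}\label{sec:model}

We use the following result of Sahi--Stein \cite{SS90}, in the form proved in \cite[Section 2.2]{GSS15}.

\begin{theorem}\label{thm:speh}
Let $\delta$ be a discrete series of weight $\ell+1$ that is trivial on positive scalars. Then $u(\delta,k)^\infty$ is the image of an intertwining differential operator between two smooth degenerate series of $\GL(2k,\RR)$. Both are induced from real-valued characters of $P_{(k,k)}$, and in the non-compact picture on $\RR^{k\times k}$ the operator is $\det(\partial)^\ell$.
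\end{theorem}

For $k=1$ this is the classical realization of the discrete series as the image of $(d/dx)^\ell$.

Reorder $\bk$ so that the two parts of each Speh factor of $\pi$ are adjacent. Here a discrete series counts as a Speh factor with $k=1$, and a block $u(\delta,k;s)$ with $\delta$ a discrete series has two Speh factors. Let $B_L$ be a Borel subgroup of $L$ and put
\[
Y=G/P_\bk\times L/B_L.
\]
A point of $Y$ consists of a flag of type $\bk$ in $F^q\oplus F^p$ and complete flags in $F^q$ and $F^p$. The group $L$ acts diagonally, and a direct count gives
\begin{equation}\label{eq:dimension}
\dim_FY-\dim_F(L/Z)=c>0,
\end{equation}
with $c$ as in Lemma~\ref{lem:inequality}~(3).

Fix $\tau\in\calT_\omega(L)$ and apply Theorem~\ref{thm:speh}, twisted by characters, to all Speh factors of $\pi$ and $\tau^\vee$. Smooth parabolic induction is exact. The smooth vectors of the representation $\pi\boxtimes\tau^\vee$ of $G\times L$ are therefore the image of a composition
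\[
\calD=\calD_b\circ\dots\circ\calD_1,\qquad\calD_h:C^\infty(Y,\calL_{h-1})\to C^\infty(Y,\calL_h).
\]
The $\calL_h$ are homogeneous line bundles on which the diagonal copy of $Z$ acts trivially. The operator $\calD_h$ is equivariant and acts along the fibers of a projection $Y\to Y_h$ that forgets one subspace of one flag. Each fiber is the Grassmannian of $k$-planes in a $2k$-dimensional subquotient $E'$, and on it $\calD_h$ is $\det(\partial)^\ell$. We call $k$ the \emph{size} of $\calD_h$. It is smaller than $p$, since the pair is reduced and $p\geq2$. If $F=\CC$, then $b=0$ and $\calD$ is the identity.

Let $\calL'$ be the tensor product of $\calL_b^*$ with the density bundle, and let $(\cdot\,|\,\cdot)$ be the pairing between sections of $\calL_b$ and $\calL'$. Put
\[
\beta_\tau(f,f')=\int_{L/Z}(g\cdot\calD f\,|\,f')\,dg\qquad\big(f\in C^\infty(Y,\calL_0),\ f'\in C^\infty(Y,\calL')\big).
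\]
If $f$ and $f'$ are products of sections on the two factors of $Y$, then $\calD f$ is a vector $v\otimes w$, and $f'$ restricts to a smooth functional, represented by some $v'\otimes w'$. In this case $\beta_\tau(f,f')=B_\tau(v\otimes w,v'\otimes w')$. The spaces of smooth sections on $Y$ are the completed projective tensor products of those on the factors, so the seminorm bounds for the integrand extend to all $f,f'$. Hence $\beta_\tau$ is well defined and continuous, and
\begin{equation}\label{eq:ranks}
\rank B_\tau\geq\rank\beta_\tau.
\end{equation}

\subsection{Generic stabilizers}

In this subsection we consider complex points of $Y$, $Y_h$ and $L$, and \emph{generic} means lying in a suitable non-empty Zariski open subset. For a point $y$ of $Y$ or $Y_h$, let $\fraks_y$ be the set of elements of $\frakl=\mathfrak{gl}(q,\CC)\oplus\mathfrak{gl}(p,\CC)$ that preserve all its subspaces. This is an associative algebra, and its group of units is the stabilizer of $y$.

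\begin{lemma}\label{lem:stabilizer}
\begin{enumerate}
\item For generic $y\in Y$ we have $\fraks_y=\CC$.
\item Suppose that $\calD_h$ has size one. For generic $y'\in Y_h$, either $\fraks_{y'}=\CC$, or $\fraks_{y'}=\CC\oplus\CC\epsilon$ for an idempotent $\epsilon\neq0,1$. In the second case $\epsilon$ has rank one on $E'$, and its ranks $i$ on $\CC^p$ and $j$ on $\CC^q$ satisfy $(i,j)\neq(\frac p2,\frac q2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point $y$ of $Y$ or $Y_h$ defines a representation of a quiver without cycles. Its vector spaces are $\CC^q$, $\CC^p$ and the proper subspaces in the three flags. Its arrows are the consecutive inclusions and the two projections to $\CC^q$ and $\CC^p$ of the largest proper subspace in the first flag. The endomorphism algebra is $\fraks_y$. Up to isomorphism, these representations fill the open subset of the representation space on which the inclusions and the sum of the two projections are injective.

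By a theorem of Kac \cite[Proposition 1]{Kac82}, if the generic representation of a dimension vector is indecomposable, then it has only scalar endomorphisms. So for generic $y$, either $\fraks_y=\CC$ or $\fraks_y$ contains an idempotent $\epsilon\neq0,1$.

There are finitely many $L$-conjugacy classes of idempotents $\epsilon\neq0,1$ in $\frakl$, labeled by the ranks $(i,j)$. The set of points of $Y$ preserved by $\epsilon$ has finitely many components $C$. Each is a product of flag varieties and is stable under the centralizer $L^\epsilon$. If $\mu_l$ is the rank of $\epsilon$ on the $l$-th graded piece of the first flag, then
\begin{align*}
\codim C&=(i+j)(N-i-j)-\sum_l\mu_l(k_l-\mu_l)+i(p-i)+j(q-j)\\
&=\Gamma+2i(p-i)+2j(q-j)=\Gamma+\dim(L/L^\epsilon).
\end{align*}
Thus $L\cdot C$ has codimension at least $\Gamma$, which is positive by Lemma~\ref{lem:inequality}~(1). This proves (1).

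In (2) the fibers of $Y\to Y_h$ are projective lines. By (1), $\fraks_{y'}/\CC$ injects into the tangent space of the fiber at a generic point. So $\dim\fraks_{y'}\leq2$, and an idempotent $\epsilon\neq0,1$ in $\fraks_{y'}$ is not a scalar on $E'$. Every point of $Y_h$ preserved by $\epsilon$ is the image of a point of $Y$ preserved by $\epsilon$. The image of $L\cdot C$ in $Y_h$ has codimension at least $\Gamma-1$. For $(i,j)=(\frac p2,\frac q2)$ this is positive by Lemma~\ref{lem:inequality}~(2), so these ranks do not occur generically.
\end{proof}

\begin{lemma}\label{lem:conormal}
Suppose that $\calD_h$ has size $k\geq2$. At a generic $y\in Y$ there is a covector that annihilates $\frakl\cdot y$ and at which the principal symbol of $\calD_h$ does not vanish.
\end{lemma}

The proof is a computation in linear algebra, given in Appendix~\ref{app:conormal}.

\subsection{Radial parts}

By Lemma~\ref{lem:stabilizer}~(1) and Rosenlicht's theorem \cite{Ros56}, there is a non-empty $L$-stable Zariski open subset $Y^\circ\subseteq Y$, defined over $F$, on which $L/Z$ acts freely and whose orbits are the fibers of a smooth morphism to a smooth variety. We shrink $Y^\circ$ so that the conclusions of Lemmas~\ref{lem:stabilizer} and \ref{lem:conormal} hold at all its points and at their images in the $Y_h$.

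We return to $F$-points. Since the action is free, two $F$-points in the same fiber differ by an $F$-point of $L/Z$. Hence $Y^\circ$ is a principal $L/Z$-bundle over a manifold $\Sigma$, and $\dim\Sigma>0$ by \eqref{eq:dimension}. The $L$-invariant sections of $\calL_h$ over $Y^\circ$ are the sections of a line bundle on $\Sigma$. So $\calD_h$ induces a differential operator $\overline\calD_h$ on $\Sigma$, its \emph{radial part}.

\begin{proposition}\label{prop:radial}
For almost every $\tau\in\calT_\omega(L)$, none of the operators $\overline\calD_h$ vanishes on a non-empty open subset of $\Sigma$.
\end{proposition}

\begin{proof}
We may assume $F=\RR$. Let $y\in Y^\circ$, with image $y'\in Y_h$. The cotangent space of $\Sigma$ below $y$ is the annihilator of $\frakl\cdot y$. If the principal symbol of $\calD_h$ is non-zero on this space, or equivalently on its complexification, then $\overline\calD_h$ is non-zero at that point. For size $k\geq2$ this holds by Lemma~\ref{lem:conormal}. It also holds if $k=1$ and $\fraks_{y'}=\CC$, because then the fiber through $y$ is not tangent to the orbit.

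There remains the case $k=1$ and $\fraks_{y'}=\CC\oplus\CC\epsilon$. The only non-trivial idempotents in this algebra are $\epsilon$ and $1-\epsilon$. They have different pairs of ranks, so $\epsilon$ is fixed by complex conjugation. The group $\exp(\RR\epsilon)\subseteq L$ preserves the fiber $\mathbb P(E')$ and acts on it by dilations in a suitable affine coordinate $x$. The point $y$ is not fixed, so $x(y)\neq0,\infty$.

The bundle $\calL_{h-1}$ is defined by characters of the determinants of the graded pieces of the three flags. Write these characters as $t\mapsto t^{\lambda_\nu}$ for $t>0$, and let $\epsilon_\nu$ be the ranks of $\epsilon$ on the graded pieces at the fixed point $x=0$. In the non-compact picture of the fiber, $\exp(u\epsilon)$ multiplies the trivializing section by $\exp(u\sum_\nu\lambda_\nu\epsilon_\nu)$. On the half-line through $y$, an $L$-invariant section is therefore a multiple of $|x|^\lambda$, where $\lambda=\pm\sum_\nu\lambda_\nu\epsilon_\nu$. Now
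\[
\Big(\frac d{dx}\Big)^\ell|x|^\lambda=\pm\lambda(\lambda-1)\cdots(\lambda-\ell+1)|x|^{\lambda-\ell}.
\]
So $\overline\calD_h$ is non-zero below $y$ as soon as $\Im\lambda\neq0$.

Use the parameters $t_\gamma$ of $\tau$ from Section~\ref{sec:plancherel}. Let $r_\gamma\in\{0,\dots,e_\gamma\}$ be the total rank of $\epsilon$ on the graded pieces that belong to the factor $\delta_\gamma$. By Theorem~\ref{thm:speh},
\[
\pm\Im\lambda=\sum_\gamma r_\gamma t_\gamma+c_0,
\]
where $c_0$ depends only on $\pi$ and the ranks $\epsilon_\nu$. This function is constant on a hyperplane $\sum_\gamma e_\gamma t_\gamma=\mathrm{const}$ only if there is a number $\vartheta$ with $r_\gamma=\vartheta e_\gamma$ for all $\gamma$. In that case $\vartheta\in\{0,\frac12,1\}$ and $(i,j)=(\vartheta p,\vartheta q)$, which Lemma~\ref{lem:stabilizer}~(2) excludes. There are finitely many possible systems of ranks and countably many families of $\tau$. Hence $\Im\lambda\neq0$ outside a null set that does not depend on $y$.
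\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Let $\tau$ be as in Proposition~\ref{prop:radial}. On a dense open subset of $\Sigma$, each $\overline\calD_h$ has locally constant order and a non-zero principal symbol at every point. A product of non-zero polynomials is non-zero. So the radial part $\overline\calD=\overline\calD_b\circ\dots\circ\overline\calD_1$ of $\calD$ vanishes on no non-empty open set.

If $f$ and $f'$ have compact support in $Y^\circ$, then
\[
\beta_\tau(f,f')=(\calD f^L\,|\,f'),\qquad\text{where }f^L=\int_{L/Z}g\cdot f\,dg.
\]
Every compactly supported section on $\Sigma$ is of the form $f^L$. Since $\dim\Sigma>0$, we can choose infinitely many disjoint non-empty open sets $\Sigma_1,\Sigma_2,\ldots$ in $\Sigma$. For each $n$ there are $f_n,f_n'$, compactly supported over $\Sigma_n$, with $\beta_\tau(f_n,f_n')\neq0$. As $\calD$ is local, $\beta_\tau(f_n,f_{n'}')=0$ for $n\neq n'$. Thus $\beta_\tau$ has infinite rank, and the theorem follows from \eqref{eq:ranks} and Proposition~\ref{prop:rank}.
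\end{proof}

\section{The decomposition for arbitrary Levi subgroups}\label{sec:branching}

We now assemble the proof of Theorem~\ref{thm:A}, by induction on the number $r$ of factors, and record two special cases.

\subsection{Two factors}

Let $L=G_q\times G_p$ with $p\leq q$, and let $(\pi^*,M)$ be the reduced pair of Corollary~\ref{cor:reduction}. Then $\pi^*$ has depth $d$. If $d=2$, the pair satisfies (S1), and we obtain part (1) of the theorem.

Let $d\geq3$, so that $N-k_1\geq2$. The reduced pair satisfies (S2) if and only if $p=1$. Assume $p\geq2$. Since the parts $\min(k_l,m_2)$ add up to $m_1+m_2\geq2m_2$, the reduced pair satisfies (S3) or (S4) if and only if $d=3$ and $k_3=1$. It satisfies (S5) if and only if $d=3$, $k_3\geq2$ and $p=2$, which is case (b). Finally, $m_2=2$ and $\pi^*=\chi_2\times D$ with $D$ a discrete series if and only if $(\pi,L)$ is in case (a). Theorem~\ref{thm:A} for $r=2$ now follows from Corollary~\ref{cor:reduction}, Proposition~\ref{prop:spherical} and Theorem~\ref{thm:infinite}.

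\subsection{More than two factors}

Let $r\geq3$, and put $N'=N-n_r$ and $L'=G_{n_1}\times\dots\times G_{n_{r-1}}$. We first restrict to $G_{N'}\times G_{n_r}$. By the previous subsection the constituents are
\[
\pi_\sigma\boxtimes(\alpha_r\times\tau_r),\qquad\pi_\sigma=A^{n_r}\pi\times\sigma,
\]
with $\sigma\in\calT(G_{m'})$ and $m'=\sum_l\min(k_l,n_r)-n_r$. We then apply the induction hypothesis to $\pi_\sigma|_{L'}$. For $i<r$ we have $A^{N'-n_i}\pi_\sigma=\alpha_i$, and the condition on central characters is $\omega_{\tau_1}\cdots\omega_{\tau_{r-1}}=\omega/\omega_{\tau_r}$. Note also that for $m=1$ the formula in Theorem~\ref{thm:A}~(1) has the form of (2), with $\mult=1$ and $\Omega=\emptyset$.

Suppose first that $d=2$. Then $k_1>n_r$ and $m'=\min(k_2,n_r)$, and $\sigma=\eta_\pi\tau_r^\vee$ is determined by $\tau_r$. So the multiplicities in $\pi|_L$ are those in $\pi_\sigma|_{L'}$. The type of $\pi_\sigma$ consists of $k_1-n_r$, of $k_2-n_r$ if this is positive, and of $m'$ ones. There are three possibilities:
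\begin{itemize}
\item If $k_2=1$, the type is $(N'-1,1)$ and the multiplicity is one.
\item If $k_2=2$, or if $k_2>2$ and $n_r=1$, then $\pi_\sigma$ has depth three and smallest part one. The multiplicity is one for $r=3$ and infinite for $r\geq4$.
\item If $k_2\geq3$ and $n_r\geq2$, then $\pi_\sigma$ has depth at least four and $n_{r-1}\geq2$. The multiplicity is infinite.
\end{itemize}
Since the type of $\pi_\sigma$ has a part equal to one, the set $\Omega$ for $(\pi_\sigma,L')$ can be non-empty only in case (a). That case occurs exactly when $r=3$, $k_2=2\leq n_3$ and $\sigma$ is a discrete series. It produces the set $\Omega$ in (c).

Now suppose that $d\geq3$. Then $m'\geq2$, and either $\pi_\sigma$ has depth at least three or $N'=2$. By induction, $\pi|_L$ is an integral over $\calT_\omega(M)$ with respect to $d\tau$, with some multiplicity function. If $\sigma$ is a product of characters of $G_1$, then $(\sigma,\tau_r)$ is not excluded in the first step, and the set $\Omega$ for $(\pi_\sigma,L')$ is empty. Every such $\sigma$ with the correct central character therefore contributes almost all $(\tau_1,\dots,\tau_{r-1})$. For fixed $\tau_r$, these $\sigma$ form a set of positive measure without atoms, because $m'\geq2$. Hence the multiplicity is infinite almost everywhere. This completes the proof of Theorem~\ref{thm:A}.\qed

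\subsection{Special cases}

\begin{corollary}\label{cor:speh}
Let $\pi_n$ be a Speh representation $u(\delta,n)$ or a Stein complementary series $u(\chi,n;s)$ of $G_{2n}$, and let $\eta=\omega_\delta$ or $\eta=\chi^2$, respectively. For $1\leq p\leq n$,
\[
\pi_n|_{G_{2n-p}\times G_p}\simeq\int^\oplus_{\calT(G_p)}(\pi_{n-p}\times\tau)\boxtimes\eta\tau^\vee\,d\tau.
\]
\end{corollary}

\begin{corollary}
Let $\pi$ be an infinite-dimensional irreducible unitary representation of $G_N$, let $1\leq n<N$, and let $A^{N-n}\pi$ be a representation of $G_{n-m}$. Then
\[
\pi|_{G_n}\simeq\mult\cdot\int^\oplus_{\calT(G_m)}A^{N-n}\pi\times\tau\,d\tau,
\]
where $\mult=1$ for $n=N-1$ and $\mult=\infty$ otherwise.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:A} to $G_n\times G_{N-n}$ and forget the second factor. Every $\tau$ survives, since $\Omega$ contains no pair in which one member is a principal series. If $N-n\geq2$, the representations of the second factor are infinite-dimensional.
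\end{proof}

\begin{remark}\label{rem:DF}
For $p=1$ and $F=\RR$, Corollary~\ref{cor:speh} gives the branching laws of \cite{DF25} for complementary series and Speh representations. The unitary degenerate series and the infinite-dimensional small quotients considered there are products of two characters, so they are covered by Theorem~\ref{thm:A}~(1) as well. Our integral runs over all characters $\sgn^\epsilon|\cdot|^\nu$ with $\nu\in i\RR$, while \cite[Theorem A]{DF25} is printed with $\nu\in i\RR_+$. The whole line is needed, because the constituents at $\nu$ and $-\nu$ have different central characters. This agrees with the Mellin decomposition in \cite[Section 4]{DF25}.
\end{remark}

\appendix

\section{Proof of Lemma~\ref{lem:inequality}}\label{app:inequality}

Put $x=2i-p$, $y=2j-q$, $z_l=2\mu_l-k_l$ and $z=x+y=\sum_lz_l$. Then
\begin{equation}\label{eq:Gamma}
4\Gamma=2pq-2xy-\sum_l(k_l^2-z_l^2).
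\end{equation}
The three statements are proved in turn.

\subsection*{Step 1}

Changing all signs, we may assume $0\leq z<N$. Suppose that $z\geq2p$. Then $x\leq p\leq z/2$ implies $xy=x(z-x)\leq p(z-p)$, so
\[
2pq-2xy\geq2p(N-z)=\sum_l2p(k_l-z_l)>\sum_l(k_l+z_l)(k_l-z_l).
\]
The last inequality is strict because $z_l<k_l$ for some $l$. Hence $\Gamma>0$.

Now suppose that $t=z/2<p$. We claim that
\[
k_l^2-z_l^2+2tz_l\leq k_l\Big(p+\frac{t^2}p\Big),
\]
with strict inequality if $k_l<p$. If $k_l\geq t$, the left hand side is at most $k_l(k_l+t^2/k_l)$, and $k\mapsto k+t^2/k$ is strictly increasing for $k\geq t$. If $k_l<t$, the left hand side is at most $2tk_l$, and $2t<p+t^2/p$. This proves the claim. Summing over $l$ and using $xy\leq t^2$, we get
\[
4\Gamma\geq2pq-2t^2+4t^2-N\Big(p+\frac{t^2}p\Big)=(q-p)\Big(p-\frac{t^2}p\Big)\geq0.
\]
If $\Gamma=0$, then $q=p$ and all parts equal $p$, so $d=2$. This proves (1).

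\subsection*{Step 2}

In (2) the numbers $p$ and $q$ are even, $x=y=0$, and \eqref{eq:Gamma} becomes
\[
4\Gamma=p(q-p)+\sum_l\big(k_l(p-k_l)+z_l^2\big).
\]
Each part $k_l<p$ contributes at least $p$ to the sum. Indeed, $z_l$ is odd if $k_l\in\{1,p-1\}$, and otherwise $k_l(p-k_l)\geq2(p-2)\geq p$. Suppose that $\Gamma\leq1$. If $q=p$, then $d\geq3$ forces at least two parts smaller than $p$, so $p=2$ and $\bk=(2,1,1)$. If $q>p$, then $q-p\geq2$, so $p=2$, $q=4$ and $\bk=(2,2,2)$. These are instances of (S3) and (S5), which proves (2).

\subsection*{Step 3}

Let $f$ be the number of parts smaller than $p$. Then
\[
2c=(p-1)(q-p-2)+\sum_lk_l(p-k_l)\geq(p-1)(q-p-2+f),
\]
with equality only if all these parts lie in $\{1,p-1\}$. Since $d\geq3$ and $p\geq2$, we have $f\geq2$ if $q=p$, and $f\geq1$ if $q=p+1$. So $c\geq0$. If $c=0$, then $(q-p,f)$ is $(0,2)$, $(1,1)$ or $(2,0)$. Reducing $\sum_lk_l=p+q$ modulo $p$, we find that (S3), (S4) or (S5) holds, respectively. This proves (3).\qed

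\section{Proof of Lemma~\ref{lem:conormal}}\label{app:conormal}

We work over $\CC$ and proceed in four steps. Since $k\geq2$, the operator $\calD_h$ belongs to a Speh factor of $\pi$. So $E'$ is a subquotient of $\CC^q\oplus\CC^p$, and $k<p\leq q$.

\subsection*{Step 1}

Let $y'\in Y_h$ be the image of $y$. The intersection of $\frakl\cdot y$ with the tangent space of the fiber is $\fraks_{y'}\cdot y$. A covector on the fiber that annihilates $\fraks_{y'}\cdot y$ therefore extends to a covector on $Y$ that annihilates $\frakl\cdot y$. Covectors on the fiber are $k\times k$ matrices $\xi$, and the symbol of $\calD_h$ is $\det(\xi)^\ell$.

Over the open set where $\fraks_y=\CC$, the annihilators of $\frakl\cdot y$ form a vector bundle, so the required property is open there. It is thus enough to show the following: for a Zariski dense set of $y'$ and generic $y$ in the fiber, some invertible $\xi$ annihilates $\fraks_{y'}\cdot y$.

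\subsection*{Step 2}

We bound the image of $\fraks_{y'}$ in $\mathfrak{gl}(E')$. Consider a decomposition $E=E_1\oplus\dots\oplus E_n$ with a complete flag in each summand. It determines two complete flags in $E$, formed by the spaces
\[
E_1\oplus\dots\oplus E_{i-1}\oplus W\qquad\text{and}\qquad W\oplus E_{i+1}\oplus\dots\oplus E_n,
\]
respectively, where $W$ runs through the flag of $E_i$ and $1\leq i\leq n$. We say that such a pair of flags has \emph{shape} $(\dim E_1,\dots,\dim E_n)$. An endomorphism that preserves both flags preserves each $E_i$ and its flag.

Let $\varphi$ be a linear form that is non-zero on the first line $\CC v_i$ of the flag of each $E_i$, and normalize $\varphi(v_i)=1$. The two flags induced on $H=\ker\varphi$ are those attached to
\[
H=(E_1\cap H)\oplus\CC(v_1-v_2)\oplus(E_2\cap H)\oplus\dots\oplus\CC(v_{n-1}-v_n)\oplus(E_n\cap H).
\]
So passing to a generic hyperplane lowers each entry of the shape by one and inserts entries equal to one. Entries equal to zero are deleted. Duality reverses the shape, so the same holds for the quotient by a generic line.

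Start with the pair of shape $(q,p)$ given by the complete flags of $y'$ in $\CC^q$ and $\CC^p$. For a dense set of $y'$, the subquotient $E'$ is reached by $N-2k$ such generic steps. The two flags induced on $E'$ do not depend on the intermediate steps, and $\fraks_{y'}$ preserves them. Their shape has at most two entries larger than one, namely $2k-p$ and $2k-q$, and both are at most $k-1$.

Let $e_1,\dots,e_k$ be the standard basis of $\CC^k$ and put $W_j=\CC e_1\oplus\dots\oplus\CC e_j$. Let $\frakc\subseteq\mathfrak{gl}(k,\CC)$ be the algebra that preserves all $W_j$ and the line $\CC e_k$. By regrouping the summands, we can identify $E'$ with $\CC^k\oplus\CC^k$ in such a way that $\fraks_{y'}$ acts through $\frakc\oplus\frakc$.

\subsection*{Step 3}

Parameterize an open subset of the fiber by the graphs of $x\in\GL(k,\CC)$. The tangent vectors produced by $\frakc\oplus\frakc$ are the values of
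\[
T_x:\frakc\oplus\frakc\to\CC^{k\times k},\qquad(b_1,b_2)\mapsto b_2x-xb_1.
\]
A matrix $\xi$ annihilates them under the trace form if and only if $x\xi$ and $\xi x$ are orthogonal to $\frakc$.

Let $w$ be the cyclic shift $e_1\mapsto e_2\mapsto\dots\mapsto e_k\mapsto e_1$. For $b\in\frakc$ we have
\[
\tr(w^{-1}b)=b_{1,k}+\sum_{j=2}^kb_{j,j-1}=0,
\]
where we use $k\geq2$. Hence for every invertible $x\in\CC[w]$, the invertible matrix $\xi=x^{-1}w^{-1}$ annihilates the image of $T_x$.

\subsection*{Step 4}

It remains to find an invertible $x\in\CC[w]$ at which $T_x$ has the largest possible rank. Near such a point the annihilators of the image of $T_x$ form a vector bundle, so they contain invertible matrices for generic $x$. The kernel of $T_x$ is isomorphic to $\frakc\cap x\frakc x^{-1}$, which always contains the scalars. We show that it can be equal to $\CC$. Consider the conditions
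\[
W_j\oplus xW_{k-j}=\CC^k,\qquad W_j\oplus xW_{k-1-j}\oplus\CC e_k=\CC^k\qquad(0\leq j\leq k-1).
\]
Each is Zariski open on $\CC[w]$ and is satisfied by $x=w^j$. So a generic $x\in\CC[w]$ is invertible and satisfies all of them.

By the first set of conditions, $\CC^k$ is the direct sum of the lines $W_j\cap xW_{k+1-j}$, $1\leq j\leq k$. Every $b\in\frakc\cap x\frakc x^{-1}$ preserves these lines. By the second set of conditions, $e_k$ has a non-zero component in each of them. Since $e_k$ is an eigenvector of $b$, it follows that $b$ is a scalar.\qed

\end{document}
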